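\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3.2cm,top=3.2cm,right=3.2cm]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Ag}{\mathcal{A}}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\uu}{\mathcal{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sp}{\operatorname{Sp}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Bost's theta integral and Arakelov invariants]{The Laplacian of Bost's theta integral and Arakelov invariants in arbitrary genus}
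\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Laplace equation for the Kawazumi--Zhang invariant in every genus $g\ge2$. Up to explicit constants, the invariant is the Laplacian on Siegel space of the integral of $\log\|\theta\|$ over the jacobian. Equivalently, it is $1/2\pi$ times the mean of $|\nabla^2\theta|^2/|\nabla\theta|^2$ over the theta divisor. The Faltings delta-invariant and the Hain--Reed invariant are therefore obtained from the same integral by invariant differential operators. In genus two we recover the eigenvalue equation of D'Hoker, Green, Pioline and Russo. Our formula extends the Kawazumi--Zhang invariant to a function on $\Ag_g$ that is at least $(g-1)/2$ everywhere and has mean value exactly $(g+1)/2$. In particular, the mean of the invariant over $\mm_3$ for the Siegel measure is $2$.
\end{abstract}

\maketitle

\section{Introduction}

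\subsection{Motivation and background}
Two real invariants of a compact connected Riemann surface $X$ of genus $g\ge2$ control the archimedean side of intersection theory on arithmetic surfaces. The invariant $\delta(X)$ of Faltings \cite{fa} enters the arithmetic Noether formula. The invariant $\varphi(X)$ of Kawazumi \cite{kaw} and Zhang \cite{zh} enters the formula for the height of the Gross--Schoen cycle. Both are defined by potential theory on $X$. By Torelli's theorem they depend only on a period matrix, and one would like to know how.

Part of the answer is provided by the integral
\[ \log\|H\| = \int_J \log\|\theta\| \]
of the normalized Riemann theta function against the Haar probability measure of the jacobian $J$, which goes back to Bost \cite{bost}. Wilms \cite[Theorem~1.1]{wilms} proved that
\begin{equation}\label{wilms}
\delta(X) = -24\log\|H\|(X)+2\varphi(X)-8g\log(2\pi).
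\end{equation}
Thus one further relation is needed. In genus two it is supplied by the Igusa cusp form \cite{bost, dj_adm}. In genus three de Jong \cite{dj_frob} obtained it from a second integral $\log\|K\|$, built from a theta function of Frobenius that is special to this genus. In arbitrary genus Wilms \cite{wilms} gave a formula involving a second logarithmic integral, taken over the theta divisor.

A different kind of information came from string theory. D'Hoker, Green, Pioline and Russo \cite{dgpr} showed that $\Delta\varphi=5\varphi$ on $\mm_2$, where $\Delta$ is the Laplacian of the Siegel metric. This allowed them to integrate $\varphi$ over $\mm_2$, and it led Pioline \cite{pioline} to a description of $\varphi$ as a theta lift. They also found that $\varphi$ satisfies no such eigenvalue equation when $g\ge3$.

\subsection{Aim of this paper}
We show that no second integral is necessary, and that the Laplace equation has a simple form valid in every genus. The point is to apply the Laplacian to $\log\|H\|$ rather than to $\varphi$, and to differentiate in all directions of Siegel space, including those that leave the jacobian locus.

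\subsection{Main result}
Let $\HH_g$ be the Siegel upper half space. For $\tau\in\HH_g$ let $(A_\tau,\varTheta_\tau)$ be the associated principally polarized abelian variety. The polarization gives $A_\tau$ a flat metric, for which $\varTheta_\tau$ has volume $g$. We write $\dd A$ for the volume form of $\varTheta_\tau$, and $\nabla\theta$, $\nabla^2\theta$ for the first two holomorphic covariant derivatives of the theta function, see Section~\ref{sec:cov}. We put
\begin{equation}\label{defPhi}
\varPhi(\tau)=\frac{1}{2\pi g}\int_{\varTheta_\tau}\frac{|\nabla^2\theta|^2}{|\nabla\theta|^2}\,\dd A\ \in[0,\infty].
\end{equation}
Both $\varPhi$ and $\log\|H\|$ are functions on $\Ag_g=\Sp(2g,\zz)\backslash\HH_g$. The Laplacian $\Delta$ of $\HH_g$ is normalized as in \cite{dgpr}, see \eqref{laplacian}.

\begin{mainthm}\label{main}
Let $g\ge2$. The distribution $\Delta\log\|H\|$ on $\HH_g$ is a locally integrable function, continuous on the set of indecomposable period matrices. If $X$ is a compact connected Riemann surface of genus $g$ with period matrix $\tau$, then
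\begin{align}
\varphi(X)&=\varPhi(\tau)=\frac4g\,\Delta\log\|H\|(\tau)+\frac{g+1}{2},\label{main_phi}\\
\delta(X)&=\Big(\frac8g\,\Delta-24\Big)\log\|H\|(\tau)+g+1-8g\log(2\pi).\label{main_delta}
\end{align}
\end{mainthm}

The first equality in \eqref{main_phi} contains neither a Green's function nor a logarithm. We in fact determine the whole complex Hessian of $\log\|H\|$ at a jacobian (Theorem~\ref{hessian}), and \eqref{main_phi} is its trace.

\subsection{Mean values}
Since a Laplacian should integrate to zero, \eqref{main_phi} predicts the mean value of $\varPhi$. We write $\dd\tau$ for the invariant measure on $\Ag_g$ of total mass one.

\begin{mainthm}\label{mean}
Let $g\ge2$. The function $\varPhi\colon\Ag_g\to[0,\infty]$ is continuous, and it is finite exactly on the indecomposable locus. One has
\[ \varPhi\ge\frac{g-1}{2},\qquad \int_{\Ag_g}\varPhi\,\dd\tau=\frac{g+1}{2}. \]
In particular the Kawazumi--Zhang invariant has mean value $2$ on $\mm_3$ for the Siegel measure.
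\end{mainthm}

For $g=2$ the mean value $3/2$ is the one found in \cite{dgpr}, where it confirmed a prediction of S-duality.

Theorem~\ref{mean} also shows that jacobians are atypical. By Markov's inequality, the locus $\varPhi\ge(g-1)/2+t$ has measure at most $1/t$ for each $t>0$. On the other hand, Wilms \cite{wilms_lower} has shown that $\varphi(X)>g-2\log g$ for $g\ge3$. So in large genus $\varPhi$ is, at every jacobian, at least about twice its typical value.

\subsection{Related work}
In directions tangent to $\mm_g$, the second variation of $\varphi$ was computed by Kawazumi \cite{kaw, kaw_twisted} and in \cite{dgpr}, and that of $\log\|H\|$ by Wilms \cite{wilms}. The paper \cite{kaw_twisted} is the closest to ours. It introduces a tensor-valued refinement of $\varphi$, and it relates $\varphi$ and its Laplacian to the variation of the harmonic volume. For $g\le3$ the jacobian locus is open in $\Ag_g$, and there the relation between $\varphi$ and $\Delta\log\|H\|$ should be regarded as a reformulation of these results. To our knowledge the calculation in the normal directions, the equality $\varphi=\varPhi$, and Theorem~\ref{mean} for $g\ge3$ are new. Wilms \cite{wilms} has extended $\varphi$ to indecomposable abelian varieties by another formula, and we do not claim that the two extensions agree away from jacobians.

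Our results concern the archimedean term in the height of the Gross--Schoen cycle. They do not prove Zhang's conjecture \cite{zh} that this height is non-negative.

\subsection{Structure of the paper}
Section~\ref{sec:theta} fixes notation. In Section~\ref{sec:variation} we write the Hessian of $\log\|H\|$ as the $L^2$-norm of a differential form on the theta divisor, and we find a $\dbar$-equation for this form. Section~\ref{sec:cont} deals with the singularities of the theta divisor, which are present for every jacobian once $g\ge4$. In Section~\ref{sec:jac} we solve the $\dbar$-equation on a jacobian and prove Theorem~\ref{main}. Theorem~\ref{mean} is proved in Section~\ref{sec:mean}. Section~\ref{sec:low} treats the Hain--Reed invariant and returns to genus two and three.

\section{Theta functions and the Siegel metric}\label{sec:theta}

This section collects the formulas that we use. Throughout, $g\ge2$ and vectors are columns. If $\eta$ is an $(n,0)$-form on a complex manifold of dimension $n$, then $|\eta|^2$ denotes the associated volume form, normalized so that $|\dd z_1\wedge\dots\wedge\dd z_n|^2$ is Lebesgue measure. We put $\|\eta\|^2=\int|\eta|^2$.

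\subsection{The theta integral}
For $\tau\in\HH_g$ and $z\in\cc^g$ write $Y=\Im\tau$, $y=\Im z$ and
\[ \theta(z,\tau)=\sum_{n\in\zz^g}\exp(\pi i\,{}^tn\tau n+2\pi i\,{}^tnz). \]
The zero divisor $\varTheta_\tau$ of $\theta$ on $A_\tau=\cc^g/(\zz^g+\tau\zz^g)$ is reduced. It is irreducible precisely when $\tau$ is \emph{indecomposable}, that is, when $A_\tau$ is not a non-trivial product of principally polarized abelian varieties. Integrals over $\varTheta_\tau$ are taken over its smooth locus.

Let $q\colon\uu_g\to\HH_g$ be the family of the $A_\tau$. The functions
\[ \|\theta\|_0=\exp(-\pi\,{}^tyY^{-1}y)\,|\theta|,\qquad \|\theta\|=(\det Y)^{1/4}\|\theta\|_0 \]
descend to $\uu_g$, and so does the closed form
\begin{equation}\label{betti}
\omega_0=i\,\partial\dbar\,({}^tyY^{-1}y)=\frac i2\,{}^t\alpha\wedge Y^{-1}\overline\alpha,\qquad \alpha=\dd z-\dd\tau\cdot Y^{-1}y .
\end{equation}
In \eqref{betti}, $\dd\tau$ stands for the matrix of differentials. The second expression shows that $\omega_0^{g+1}=0$. On $A_\tau$ the form $\omega_0$ defines the flat metric, the form $\omega_0^g/g!$ is the Haar probability measure, and $\dd A=\omega_0^{g-1}/(g-1)!$. We set
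\begin{equation}\label{defm}
m(\tau)=\int_{A_\tau}\log\|\theta\|_0\,\frac{\omega_0^g}{g!},\qquad\text{so that}\qquad \log\|H\|=m+\frac14\log\det Y .
\end{equation}

\subsection{Covariant derivatives}\label{sec:cov}
Fix $\tau$. The coordinates $w=Y^{-1/2}z$ are unitary for the flat metric. Subscripts on $\theta$ denote derivatives with respect to $w$. The Chern connection of the metric $\|\cdot\|_0$ is given by the commuting operators
\[ \nabla_j=\frac{\partial}{\partial w_j}+2\pi i\Im w_j,\qquad\text{with}\qquad \Big[\frac{\partial}{\partial\overline w_k},\nabla_j\Big]=-\pi\delta_{jk}. \]
We write $|\nabla\theta|^2=\sum_j|\nabla_j\theta|^2$ and $|\nabla^2\theta|^2=\sum_{j,k}|\nabla_j\nabla_k\theta|^2$. Their quotient is intrinsic to $(A_\tau,\varTheta_\tau)$. At the zeroes of $\theta$ one has
\begin{equation}\label{onTheta}
\nabla_j\theta=\theta_j,\qquad \nabla_j\nabla_k\theta=\theta_{jk}+2\pi i\,(\theta_k\Im w_j+\theta_j\Im w_k).
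\end{equation}
For a complex symmetric matrix $M$ we put
\[ \theta_M=\sum_{j,k}M_{jk}\nabla_j\nabla_k\theta . \]
As $\theta$ is holomorphic, the commutation rule gives
\begin{equation}\label{dbar_thetaM}
\dbar\,\theta_M=-2\pi\sum_{j,k}M_{jk}\,\nabla_j\theta\,\dd\overline w_k .
\end{equation}

\subsection{The Laplacian}
To a symmetric matrix $M$ we attach the tangent vector $\xi=Y^{1/2}MY^{1/2}$ of $\HH_g$ at $\tau$. Its squared length in the Siegel metric is $\sum_{j,k}|M_{jk}|^2$. For a function $f$ we denote by $f_{M\overline M}(\tau)$ the value of the complex Hessian of $f$ on $\xi$. Thus, for smooth $f$, it equals $\partial_t\partial_{\overline t}f(\tau+t\xi)$ at $t=0$.

Let $M^\nu$ run through an orthonormal basis of the symmetric matrices, so that
\begin{equation}\label{complete}
\sum_\nu M^\nu_{jk}\overline{M^\nu_{j'k'}}=\tfrac12(\delta_{jj'}\delta_{kk'}+\delta_{jk'}\delta_{kj'}).
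\end{equation}
The Laplacian of the Siegel metric is
\begin{equation}\label{laplacian}
\Delta f=4\sum_\nu f_{M^\nu\overline{M^\nu}}.
\end{equation}
Expanding $\log\det(1+\Im(tM))$ to second order gives $(\log\det Y)_{M\overline M}=-\frac14\tr M\overline M$. Hence
\begin{equation}\label{logdet}
\Delta\log\det Y=-\frac{g(g+1)}2 .
\end{equation}

\section{The second variation of the theta integral}\label{sec:variation}

Nothing in this section is special to jacobians. We define
\begin{equation}\label{defQ}
Q_\tau(M)=\frac1{32\pi}\int_{\varTheta_\tau}\frac{|\theta_M|^2}{|\nabla\theta|^2}\,\dd A .
\end{equation}
By \eqref{complete} we have $\sum_\nu|\theta_{M^\nu}|^2=|\nabla^2\theta|^2$, and therefore
\begin{equation}\label{traceQ}
\sum_\nu Q_\tau(M^\nu)=\frac g{16}\,\varPhi(\tau).
\end{equation}

\subsection{The Hessian}
As in \cite{wilms} and \cite{dj_frob}, we start from the Poincar\'e--Lelong formula. We then use the heat equation to evaluate the resulting fiber integral.

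\begin{prop}\label{second_var}
The current $\partial\dbar m$ on $\HH_g$ has locally integrable coefficients, and $m_{M\overline M}(\tau)=Q_\tau(M)$ for almost all $\tau$. In particular $\varPhi$ is locally integrable, and
\begin{equation}\label{distr}
\Delta\log\|H\|=\frac g4\,\varPhi-\frac{g(g+1)}8
\end{equation}
as distributions on all of $\HH_g$.
\end{prop}

\begin{proof}
Let $\varTheta\subset\uu_g$ be the divisor of $\theta$. By Poincar\'e--Lelong, $\frac i\pi\partial\dbar\log\|\theta\|_0=\delta_\varTheta-\omega_0$. We multiply by the closed form $\omega_0^g/g!$, use that $\omega_0^{g+1}=0$, and push forward along the proper map $q$. This gives
\begin{equation}\label{push}
\frac i\pi\,\partial\dbar m=q_*\Big(\delta_\varTheta\wedge\frac{\omega_0^g}{g!}\Big).
\end{equation}
On a test form, the right hand side is an absolutely convergent integral over $\varTheta$. The analytic subset of $\varTheta$ where $\dd_z\theta=0$ is nowhere dense, because the $\varTheta_\tau$ are reduced, so it may be discarded. On its complement $q$ is a submersion. By Fubini's theorem, \eqref{push} is a locally integrable form, given almost everywhere by integration along the fibers.

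To evaluate the fiber integral on $\xi=Y^{1/2}MY^{1/2}$, we restrict to the line $\tau+t\xi$ and work at $t=0$. Put $\beta=Y^{-1/2}\alpha=\dd w-(M\Im w)\,\dd t$. By \eqref{betti} we have $\omega_0^g/g!=|\beta_1\wedge\dots\wedge\beta_g|^2$ on the part of $\varTheta$ above the line. The heat equation reads $\partial_t\theta=\frac1{4\pi i}\sum_{j,k}M_{jk}\theta_{jk}$. Together with \eqref{onTheta} it shows that, on $\varTheta$,
\[ 0=\dd\theta=\sum_j\theta_j\beta_j+\frac{\theta_M}{4\pi i}\,\dd t . \]
At a given smooth point of $\varTheta_\tau$, a unitary change of frame makes $\theta_1=\dots=\theta_{g-1}=0$. Then $\beta_g=-\theta_M\,\dd t/(4\pi i\,\theta_g)$, and so
\[ \frac{\omega_0^g}{g!}=\frac{|\theta_M|^2}{16\pi^2|\nabla\theta|^2}\,\dd A\wedge|\dd t|^2 . \]
The left hand side of \eqref{push} contributes $\frac2\pi\,m_{M\overline M}\,|\dd t|^2$, whence $m_{M\overline M}=Q_\tau(M)$. Equation \eqref{distr} now follows from \eqref{defm}, \eqref{laplacian}, \eqref{logdet} and \eqref{traceQ}.
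\end{proof}

\subsection{A differential form on the theta divisor}
Suppose that $\tau$ is indecomposable. By a theorem of Ein and Lazarsfeld \cite[Theorem~1]{el}, the divisor $\varTheta_\tau$ is then normal and has rational singularities.

Write $\varOmega=\dd w_1\wedge\dots\wedge\dd w_g$, and let $\iota_j$ be contraction with $\partial/\partial w_j$. Let $\rho$ be the residue form on the smooth part of $\{\theta=0\}$, determined by $\dd\theta\wedge\rho=\varOmega$. On this smooth part one has
\begin{equation}\label{residue}
\theta_j\,\rho=\iota_j\varOmega,\qquad |\rho|^2=\frac{\dd A}{|\nabla\theta|^2}.
\end{equation}
The factors of automorphy of $\theta_M$ and $\rho$ are inverse to each other. Thus
\[ \eta_M=\theta_M\,\rho \]
is a $(g-1,0)$-form on the smooth locus of $\varTheta_\tau$.

\begin{lem}\label{eta}
The form $\eta_M$ pulls back to a $C^\infty$ form on every resolution of $\varTheta_\tau$. Moreover:
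\begin{enumerate}
\item[(a)] $Q_\tau(M)=\|\eta_M\|^2/(32\pi)$;
\item[(b)] $\dbar\eta_M=-2\pi\sum_{j,k}M_{jk}\,\dd\overline w_k\wedge\iota_j\varOmega$;
\item[(c)] $\eta_M$ is orthogonal on $\varTheta_\tau$ to $\iota_1\varOmega,\dots,\iota_g\varOmega$.
\end{enumerate}
\end{lem}

\begin{proof}
Locally $\rho$ generates the dualizing sheaf of $\varTheta_\tau$. Since the singularities are rational, it pulls back to a holomorphic form on any resolution. The function $\theta_M$ is smooth on $\cc^g$, so the first claim follows. Parts (a) and (b) follow from \eqref{residue}, combined with \eqref{defQ} and \eqref{dbar_thetaM} respectively.

For (c), note that $\theta$ and $\theta_M$ are even functions of $w$. The involution $[-1]$ of $\varTheta_\tau$ therefore multiplies $\eta_M$ by $(-1)^g$, whereas it multiplies $\iota_j\varOmega$ by $(-1)^{g-1}$. It preserves the $L^2$ inner product, which proves (c).
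\end{proof}

\section{Continuity}\label{sec:cont}

Proposition~\ref{second_var} determines the Hessian only almost everywhere, and for $g\ge4$ the jacobians form a set of measure zero. We therefore need the following.

\begin{prop}\label{continuity}
For each $M$, the function $\tau\mapsto Q_\tau(M)$ is finite and continuous on the indecomposable locus. The function $\varPhi\colon\HH_g\to[0,\infty]$ is continuous, and it is infinite at every decomposable $\tau$.
\end{prop}

The proof uses two known results.
\begin{enumerate}
\item[(i)] (Cluckers--Musta\c{t}\u{a} \cite{cm}.) If the hypersurface $\{f=0\}$ in a smooth complex variety has rational singularities, then the ideal $(f)+J_f^2$ has log canonical threshold greater than $1$. Here $J_f$ is the Jacobian ideal. Equivalently, $(|f|^2+|\dd f|^4)^{-c}$ is locally integrable for some $c>1$.
\item[(ii)] (Demailly--Koll\'ar \cite[Main Theorem~0.2]{dk}.) Let $\psi$ be plurisubharmonic, suppose that $e^{-2c'\psi}$ is integrable near a compact set $K$, and let $0<c<c'$. If plurisubharmonic functions $\psi_n$ converge to $\psi$ in $L^1_{\mathrm{loc}}$, then $e^{-2c\psi_n}\to e^{-2c\psi}$ in $L^1$ on a neighborhood of $K$.
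\end{enumerate}

\begin{proof}
Choose a continuous, compactly supported function $\chi\ge0$ on $\rr^{2g}$ whose $\zz^{2g}$-translates sum to $1$. View it as a function of $z=\tau a+b$, with $(a,b)\in\rr^{2g}$. Then $32\pi\,Q_\tau(M)$ is the integral of $\chi\,|\theta_M|^2\,|\nabla\theta|^{-2}\,\dd A$ over the zero set $Z_\tau\subset\cc^g$ of $\theta(\cdot,\tau)$.

If we insert a continuous cut-off that vanishes where $|\dd_z\theta|$ is small, the integral becomes continuous in $\tau$ by the implicit function theorem. Hence $Q_\tau(M)$ is an increasing limit of continuous functions, and $\varPhi$ is lower semicontinuous.

Let $\tau_0$ be indecomposable. For $\tau$ near $\tau_0$ the support of $\chi$ lies in a fixed compact set $K\subset\cc^g$, the function $\theta_M$ is bounded on $K$, and the flat metric is uniformly comparable with the standard one. For $r>0$ put
\[ S_{\tau,r}=\{z\in Z_\tau\cap K:\ r\le|\dd_z\theta|\le2r\}. \]
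We claim that there are constants $c>1$ and $C$ such that
\begin{equation}\label{area}
\vol_{2g-2}(S_{\tau,r})\le C\,r^{4c-2}
\end{equation}
for all small $r$ and all $\tau$ near $\tau_0$. Granting this, the set $S_{\tau,r}$ contributes $O(r^{4c-4})$ to the integral. Summing over dyadic values of $r$ shows that the truncated integrals converge uniformly near $\tau_0$. This gives the first assertion.

To prove \eqref{area}, consider the plurisubharmonic functions $\psi_\tau=\frac12\log(|\theta|^2+|\dd_z\theta|^4)$ on $\cc^g$. They depend continuously on $\tau$ in $L^1_{\mathrm{loc}}$. The divisor $\varTheta_{\tau_0}$ has rational singularities, and the integrability in (i) does not depend on the choice of a local equation. By (i) and (ii) there are $c>1$ and a neighborhood $U$ of $K$ such that $\int_Ue^{-2c\psi_\tau}$ is bounded for $\tau$ near $\tau_0$. Consequently
\begin{equation}\label{sublevel}
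\vol_{2g}\{z\in U:\ |\theta|+|\dd_z\theta|^2\le s\}=O(s^{2c}),
\end{equation}
uniformly in $\tau$.

The second derivatives of $\theta$ are uniformly bounded near $K$. So there is an $\epsilon>0$ such that, for small $r$ and $z_0\in S_{\tau,r}$, the differential $\dd_z\theta$ stays within $r/4$ of its value at $z_0$ on the ball $B=B(z_0,\epsilon r)\subset U$. This has two consequences. First, $|\theta|+|\dd_z\theta|^2=O(r^2)$ on $B$. Second, $Z_\tau\cap B$ is a $1$-Lipschitz graph over a subset of its tangent hyperplane at $z_0$, so it has volume $O(r^{2g-2})$.

Now choose a maximal $\epsilon r$-separated subset of $S_{\tau,r}$. The balls of radius $\epsilon r/2$ around its points are disjoint, so by \eqref{sublevel} it has $O(r^{4c-2g})$ elements. The balls of radius $\epsilon r$ cover $S_{\tau,r}$, and \eqref{area} follows.

Finally let $\tau$ be decomposable, say $A_\tau=A'\times A''$ and $\theta=\theta'\theta''$. Along the component $\varTheta'\times A''$, the mixed second derivatives give
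\[ \frac{|\nabla^2\theta|^2}{|\nabla\theta|^2}\ge2\,\frac{|\nabla\theta''|^2}{|\theta''|^2}. \]
The right hand side is not integrable on $A''$ near a smooth point of $\varTheta''$. Thus $\varPhi(\tau)=\infty$, and continuity at $\tau$ follows from lower semicontinuity.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:jac}

We now let $\tau$ be a period matrix of a compact connected Riemann surface $X$ of genus $g$. It is indecomposable.

\subsection{The Kawazumi--Zhang invariant}
Let $\omega_j$ be the pullback of $\dd w_j$ under an Abel--Jacobi map. By Riemann's bilinear relations, $\omega_1,\dots,\omega_g$ form an orthonormal basis of $H^0(X,\Omega^1_X)$. Put
\[ \nu_{jk}=\frac i2\,\omega_j\wedge\overline\omega_k,\qquad \mu=\frac1g\sum_j\nu_{jj}. \]
The Arakelov--Green's function $g_X$ is the symmetric real function on $X^2$ minus the diagonal with $\partial\dbar g_X(\cdot,x')=\pi i(\mu-\delta_{x'})$ and $\int_Xg_X(\cdot,x')\,\mu=0$. Define smooth functions
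\[ u_{jk}(x)=\int_Xg_X(x,x')\,\nu_{jk}(x'). \]
They satisfy
\begin{equation}\label{poisson}
\dbar\partial u_{jk}=\pi i(\nu_{jk}-\delta_{jk}\mu),\quad \overline{u_{jk}}=u_{kj},\quad \int_Xu_{jk}\,\mu=0,\quad \sum_ju_{jj}=0 .
\end{equation}
The Kawazumi--Zhang invariant is given by
\[ \varphi(X)=-2\sum_{j,k}\int_{X^2}g_X(x,x')\,\nu_{jk}(x)\,\nu_{kj}(x'), \]
see \cite[Proposition~2.5.3]{zh} or \cite[Section~3]{wilms_lower}. By Stokes' theorem and \eqref{poisson} we have $\|\partial u_{jk}\|^2=-\frac\pi2\int_Xu_{jk}\,\nu_{kj}$. Hence
\begin{equation}\label{energy}
E:=\sum_{j,k}\|\partial u_{jk}\|^2=\frac\pi4\,\varphi(X).
\end{equation}

\subsection{The Hessian at a jacobian}
In the next statement $M$ is arbitrary. It need not come from a deformation of $X$.

\begin{thm}\label{hessian}
Let $M$ be a complex symmetric matrix, and put $s_{lj}=\sum_kM_{jk}\,\partial u_{lk}$. Then
\[ Q_\tau(M)=\frac1{2\pi}\sum_{l<j}\|s_{lj}-s_{jl}\|^2 . \]
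\end{thm}

\begin{proof}
By Riemann's theorem, a translate of the Abel--Jacobi sum defines a map $\sigma\colon X^{g-1}\to\varTheta_\tau$ of degree $(g-1)!$. It factors through the symmetric power, which is a resolution of $\varTheta_\tau$. By Lemma~\ref{eta}, $\sigma^*\eta_M$ is a smooth $(g-1,0)$-form on $X^{g-1}$. It is invariant under the symmetric group $S_{g-1}$. We shall write it down explicitly.

For $1\le p\le g-1$ let $\sigma_p\colon X^{g-1}\to A_\tau$ be the Abel--Jacobi sum of all coordinates except $x_p$. Put
\[ \varPsi_j=\sigma^*(\iota_j\varOmega),\qquad \varPsi^p_{lj}=\sigma_p^*(\iota_l\iota_j\varOmega)=-\varPsi^p_{jl}. \]
We have $\sigma^*\dd w_l=\omega_l(x_p)+\sigma_p^*\dd w_l$, and the form $\varPsi_j$ contains exactly one differential from the $p$-th factor. Therefore, for each $p$,
\[ \varPsi_j=\sum_l\omega_l(x_p)\wedge\varPsi^p_{lj}. \]
Moreover $\sigma^*\dd\overline w_k=\sum_p\overline\omega_k(x_p)$ and $\overline\omega_k\wedge\omega_l=2i\,\nu_{lk}$. Lemma~\ref{eta}(b) thus becomes
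\begin{equation}\label{dbar_pull}
\dbar\,\sigma^*\eta_M=-4\pi i\sum_p\sum_{j,k,l}M_{jk}\,\nu_{lk}(x_p)\wedge\varPsi^p_{lj}.
\end{equation}
Since $M$ is symmetric, $\sum_{j,l}M_{jl}\varPsi^p_{lj}=0$. So we may replace $\nu_{lk}$ by $\nu_{lk}-\delta_{lk}\mu$ in \eqref{dbar_pull}. By \eqref{poisson}, the $S_{g-1}$-invariant form
\begin{equation}\label{solution}
\eta'=-4\sum_p\sum_{l<j}(s_{lj}-s_{jl})(x_p)\wedge\varPsi^p_{lj}
\end{equation}
then satisfies $\dbar\eta'=\dbar\,\sigma^*\eta_M$.

It follows that $\sigma^*\eta_M-\eta'$ is an invariant holomorphic form of top degree. By the K\"unneth formula, the space of such forms is $\bigwedge^{g-1}H^0(X,\Omega^1_X)$, which is spanned by the $\varPsi_j$. The form $\sigma^*\eta_M$ is orthogonal to the $\varPsi_j$ by Lemma~\ref{eta}(c). So is $\eta'$, because a $\partial$-exact form on $X$ is orthogonal to all holomorphic $1$-forms. We conclude that $\sigma^*\eta_M=\eta'$.

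It remains to take norms in \eqref{solution}. Terms belonging to indices $p\ne p'$ are orthogonal, since in the variable $x_p$ one of them is $\partial$-exact and the other is holomorphic. For fixed $p$, the forms $\varPsi^p_{lj}$ with $l<j$ are, up to sign, the alternating products of the distinct $(g-2)$-element subsets of the orthonormal basis. They are thus mutually orthogonal on $X^{g-2}$, each with squared norm $(g-2)!$. Hence
\[ (g-1)!\,\|\eta_M\|^2=\|\eta'\|^2=16\,(g-1)\,(g-2)!\sum_{l<j}\|s_{lj}-s_{jl}\|^2 , \]
and Lemma~\ref{eta}(a) gives the result.
\end{proof}

\subsection{Taking the trace}
Write $s^\nu_{lj}$ for the forms attached to $M^\nu$. From \eqref{complete} we find
\begin{align*}
\sum_\nu\sum_{l,j}\|s^\nu_{lj}\|^2&=\frac{g+1}2\,E,\\
\sum_\nu\sum_{l,j}\langle s^\nu_{lj},s^\nu_{jl}\rangle&=\frac12\,E+\frac12\Big\|\sum_l\partial u_{ll}\Big\|^2=\frac12\,E .
\end{align*}
The difference of the left hand sides is $\sum_\nu\sum_{l<j}\|s^\nu_{lj}-s^\nu_{jl}\|^2$. Theorem~\ref{hessian} and \eqref{energy} therefore give
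\[ \sum_\nu Q_\tau(M^\nu)=\frac1{2\pi}\cdot\frac g2\,E=\frac g{16}\,\varphi(X). \]
Comparing with \eqref{traceQ}, we obtain $\varphi(X)=\varPhi(\tau)$.

By Propositions~\ref{second_var} and~\ref{continuity}, the distribution $\Delta\log\|H\|$ is the locally integrable function on the right of \eqref{distr}, and this function is continuous on the indecomposable locus. This proves \eqref{main_phi}. Substituting in \eqref{wilms} gives \eqref{main_delta}, and Theorem~\ref{main} is proved. \qed

\section{Proof of Theorem~\ref{mean}}\label{sec:mean}

The assertions on continuity and finiteness are contained in Proposition~\ref{continuity}. We prove the other two.

\subsection{The lower bound}
The bound comes from the degree of the Gauss map. For curves, the use of such degrees to bound $\varphi$ from below is due to Wilms \cite{wilms_lower}.

We may assume that $\tau$ is indecomposable. Let $\gamma=(\theta_1:\dots:\theta_g)$ be the Gauss map from the smooth locus of $\varTheta_\tau$ to $\mathbb P^{g-1}$, and let $\omega_{\mathrm{FS}}$ be the Fubini--Study form representing the hyperplane class. At a given smooth point, choose a unitary frame with $\theta_1=\dots=\theta_{g-1}=0$. At this point $\theta_{jk}=\nabla_j\nabla_k\theta$ for $j,k<g$, and so
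\begin{equation}\label{gauss}
\pi\,\gamma^*\omega_{\mathrm{FS}}\wedge\frac{\omega_0^{g-2}}{(g-2)!}=\sum_{j,k<g}\frac{|\theta_{jk}|^2}{|\theta_g|^2}\,\dd A\le\frac{|\nabla^2\theta|^2}{|\nabla\theta|^2}\,\dd A .
\end{equation}
Let $L=\mathcal O(\varTheta_\tau)$. On a resolution of $\varTheta_\tau$ on which $\gamma$ is a morphism, $\gamma^*\mathcal O(1)$ is the pullback of $L$ twisted by a divisor lying over the singular locus. As $\varTheta_\tau$ is normal, this locus has dimension at most $g-3$, so the divisor has intersection number zero with $L^{g-2}$. Hence
\[ \int_{\varTheta_\tau}\gamma^*\omega_{\mathrm{FS}}\wedge\omega_0^{g-2}=(L^{g-1}\cdot\varTheta_\tau)=g! . \]
Integrating \eqref{gauss} yields $\pi g(g-1)\le2\pi g\,\varPhi(\tau)$, which is the required bound.

\subsection{Integrability}
To integrate \eqref{distr} we need to control $\log\|H\|$ at infinity. The following is enough.

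\begin{lem}\label{L1}
The function $\log\|H\|$ is integrable on $\Ag_g$.
\end{lem}

\begin{proof}
The mean of $\|\theta\|^2$ over $A_\tau$ is $2^{-g/2}$, so $\log\|H\|\le0$ by Jensen's inequality.

For a bound in the other direction we average over $\Re\tau$. For fixed $z$ and $\tau$, the function $s\mapsto\theta(z,\tau+s\cdot1_g)$ is a holomorphic function of $e^{\pi is}$ on a neighborhood of the closed unit disc, with value $1$ at the origin. By subharmonicity,
\[ \int_0^2\log|\theta(z,\tau+s\cdot1_g)|\,\dd s\ge0 . \]
The function $\theta$ has period $2$ in each entry of $\Re\tau$. Hence the mean of $\log|\theta(z,\tau)|$ over the box $|\Re\tau_{jk}|\le1$ is non-negative.

The points $z=x+iYa$ with $x,a\in[-\frac12,\frac12]^g$ form a fundamental domain for $A_\tau$ that is independent of $\Re\tau$. On it the Haar measure is $\dd x\,\dd a$, and $\log\|\theta\|_0=\log|\theta|-\pi\,{}^taYa$. The mean of $|\log\|H\||$ over the box is therefore at most
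\[ \frac\pi{12}\tr Y-\frac14\log\det Y . \]

On Siegel's fundamental domain one has $|\Re\tau_{jk}|\le\frac12$. The diagonal entries $y_j$ of $Y$ satisfy $\sqrt3/2\le y_1\le\dots\le y_g$, one has $|Y_{jk}|\le y_j/2$ for $j<k$, and $\det Y$ is comparable with $y_1\cdots y_g$; see \cite[Chapter~I]{klingen}. The invariant measure is a multiple of $(\det Y)^{-g-1}$ times Lebesgue measure. After integrating out $\Re\tau$ and the off-diagonal entries of $Y$, the integral of $|\log\|H\||$ is bounded by a constant times
\[ \int_{[\sqrt3/2,\infty)^g}y_g\prod_{j=1}^gy_j^{-j-1}\,\dd y_1\cdots\dd y_g . \]
This is finite because $g\ge2$.
\end{proof}

\subsection{The mean value}
Let $B_R\subset\HH_g$ be the preimage of the ball of radius $R$ around a fixed point of $\Ag_g$. Let $k(\tau,\tau')\ge0$ be a smooth kernel that depends only on the distance, vanishes at distance greater than $1$, and has integral $1$ in each variable. Let $\chi_R(\tau)$ be the integral of $k(\tau,\cdot)$ over $B_R$.

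The $\chi_R$ are smooth, compactly supported functions on the orbifold $\Ag_g$. They increase with $R$, and they equal $1$ on any given compact set once $R$ is large. By homogeneity of $\HH_g$, the functions $\Delta\chi_R$ are bounded independently of $R$. Testing \eqref{distr} against $\chi_R$ gives
\[ \frac g4\int_{\Ag_g}\chi_R\Big(\varPhi-\frac{g+1}2\Big)\dd\tau=\int_{\Ag_g}\log\|H\|\cdot\Delta\chi_R\,\dd\tau . \]
As $R\to\infty$, the right hand side tends to zero by Lemma~\ref{L1} and dominated convergence. Monotone convergence on the left shows that $\varPhi$ has mean $(g+1)/2$.

For $g=3$ the Torelli map identifies the points of $\mm_3$ with the indecomposable locus of $\Ag_3$, which has full measure. The last assertion of Theorem~\ref{mean} thus follows from Theorem~\ref{main}. \qed

\section{The Hain--Reed invariant and low genus revisited}\label{sec:low}

We finish by comparing Theorem~\ref{main} with the formulas recalled in the introduction.

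\subsection{Hain--Reed invariant}
For $g\ge3$, Hain and Reed \cite{hr} attach to the Ceresa normal function an invariant $\beta$, which is a function on $\mm_g$ defined up to an additive constant. By \cite[Theorem~1.4]{dj_second} it is represented by $\frac{2g-2}3\varphi+\frac{2g+1}3\delta$. By \eqref{wilms} it is also represented by $2g\,\varphi-8(2g+1)\log\|H\|$. Theorem~\ref{main} gives the following.

\begin{cor}
For every $g\ge3$, the Hain--Reed invariant is represented by the restriction to $\mm_g$ of $8\,(\Delta-2g-1)\log\|H\|$.
\end{cor}

\subsection{Genus two}
Let $\chi_{10}$ be the Igusa cusp form, and put $\|\chi_{10}\|=(\det Y)^5|\chi_{10}|$. By \cite{dj_adm}, the function $\varphi+\frac12\log\|\chi_{10}\|-10\log\|H\|$ is constant on $\mm_2$. There $\Delta\log\|\chi_{10}\|=-15$ by \eqref{logdet}, and $\Delta\log\|H\|=\frac12\varphi-\frac34$ by \eqref{main_phi}. Hence
\[ \Delta\varphi=\frac{15}2+10\Big(\frac12\varphi-\frac34\Big)=5\varphi . \]
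This is the equation of \cite{dgpr}. It is an eigenvalue equation because in genus two $\varphi$ is itself a multiple of $\log\|H\|$, up to a function with constant Laplacian.

\subsection{Genus three}
Let $\log\|K\|$ be the integral over the jacobian of the logarithm of the normalized Frobenius theta function. By \cite[Theorem~A]{dj_frob},
\[ \varphi=-\frac23\log\|K\|+\frac{32}3\log\|H\|+8\log2 . \]
Comparing with \eqref{main_phi}, we see that the two integrals in this formula are not independent.

\begin{cor}
On $\mm_3$ one has
\[ \log\|K\|=(16-2\Delta)\log\|H\|-3+12\log2 . \]
Moreover, up to an additive constant, $\delta-2\varphi$ is the unique integrable function $f$ on $\Ag_3$ that satisfies $\Delta f=36-18\varphi$ in the sense of distributions.
\end{cor}

\begin{proof}
The first formula is immediate. By \eqref{wilms}, \eqref{distr} and Lemma~\ref{L1}, the function $\delta-2\varphi$ is integrable and satisfies the equation.

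For uniqueness, let $h$ be an integrable harmonic function on $\Ag_3$. Then $\sqrt{1+h^2}$ is integrable, and its Laplacian $(1+h^2)^{-3/2}|\dd h|^2$ is non-negative. Testing against the functions $\chi_R$ of Section~\ref{sec:mean} shows that this Laplacian has integral zero. Thus $h$ is constant.
\end{proof}

In genus three, the Faltings delta-invariant is therefore determined up to a constant by the Kawazumi--Zhang invariant, through a Poisson equation on $\Ag_3$.

\end{document}
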